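\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sech}{sech}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{The linear pseudogap in spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the local fields in the ground state of the Sherrington-Kirkpatrick model have a limiting distribution whose density is of order $x$ near $x=0$, and that the entropy at low temperature $T$ is of order $T^2$. These exponents were predicted by Thouless, Anderson and Palmer in 1977. Our results hold for every Ising mixed $p$-spin model in any external field. The proof rests on a duality bound for the distribution of the local fields.
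\end{abstract}

\section{Introduction}

The low temperature behavior of a disordered system is governed by its cheapest excitations. In an Ising spin glass the simplest excitation is the reversal of one spin, whose cost is set by the local field acting on that spin. A basic question is therefore how many spins of a ground state feel a weak field.

For the Sherrington-Kirkpatrick (SK) model, Thouless, Anderson and Palmer \cite{TAP} predicted that the density of the local fields vanishes linearly at the origin. They predicted along with it that the entropy, and the distance from the Edwards-Anderson parameter to $1$, are of order $T^2$ as the temperature $T$ tends to zero. The linear depletion is now called the pseudogap. A stability argument suggests that there cannot be more weak fields than this \cite{PP}. The subtler half of the prediction is that there are no fewer, so that the ground state is only marginally stable; see the review \cite{MW}. The picture was later derived nonrigorously from Parisi's solution by Sommers and Dupont \cite{SD} and Pankov \cite{Pankov}.

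On the mathematical side, the Parisi formula was proved by Guerra \cite{Guerra}, Talagrand \cite{Tal} and Panchenko \cite{Pan14}, and extended to the ground state energy in \cite{ACgs}. Auffinger, Chen and Zeng \cite{ACZ} showed that replica symmetry is broken infinitely many times at zero temperature. For the SK model the support of the Parisi measure has recently been determined by Lopatto \cite{Lop1,Lop2} and, at zero temperature and zero field, in \cite{OAI}. Local fields were described at high temperature by Chatterjee \cite{Chat}, and cavity fields in generic models by Auffinger and Jagannath \cite{AJ}. Pei \cite{Pei} identified the field law of near-maximizers of the TAP free energy at upper deviations. To our knowledge, these results leave open both the pseudogap of the ground state and the order of the entropy.

This paper establishes both. Our first ingredient is a bound that resembles the duality principle of Auffinger and Chen \cite{AC}. They compute the free energy of a squared Hamiltonian by replacing the square with its affine approximations. Each of these amounts to a choice of temperature, and the conjugate variable is read from the Parisi measure. Our bound concerns a nonlinear function of the empirical distribution of the local fields. The conjugate of the temperature is replaced by the terminal law of the diffusion associated with the Parisi measure. We need only an upper bound, but with an error that is uniform in the temperature. Since the entropy is small at low temperature, the resulting bound controls every single configuration of nearly maximal energy.

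The second ingredient is an estimate for the density of this diffusion at the origin, at all scales. It uses only the optimality conditions for the Parisi measure and nothing about the shape of its support, which is why all mixed $p$-spin models are covered. In addition, we obtain the order of the number of near ground states and the second term in the expansion of the free energy of the squared Hamiltonian.

Our estimates are two-sided up to constant factors. We do not prove that the ratios converge to the constants predicted in \cite{Pankov}. We also recall that the log-concavity in Lemma \ref{shape}, and a bound of order $T^2$ for the Edwards-Anderson parameter of the zero-field SK model, occur in the line of work that began with \cite{Lop1}. We claim no priority for these two points.

\section{Pseudogap and Legendre duality}

\subsection{Main results}

Let $\Sigma_N=\{-1,1\}^N$ and $R(\sigma,\sigma')=N^{-1}\sum_i\sigma_i\sigma_i'$. Let $\xi(s)=\sum_{p\ge2}c_p^2s^p$ be nonzero with $\sum_p2^pc_p^2<\infty$. The Hamiltonian is
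$$H_N(\sigma)=H_N^0(\sigma)+h\sum_{i\le N}\sigma_i,\qquad \e H_N^0(\sigma)H_N^0(\sigma')=N\xi(R(\sigma,\sigma')),$$
where $H_N^0$ is a centered Gaussian process. By symmetry we take $h\ge0$. The local field at site $i$ is
$$h_i(\sigma)=\tfrac12\bigl(H_N(\sigma^{i,+})-H_N(\sigma^{i,-})\bigr),$$
where $\sigma^{i,\pm}$ is $\sigma$ with its $i$-th spin set to $\pm1$. At a maximizer of $H_N$, reversing spin $i$ costs $2|h_i(\sigma)|$. Put $\mathcal L_N(\sigma)=N^{-1}\sum_i\delta_{|h_i(\sigma)|}$. The limits
$$F(\beta)=\lim_{N\to\infty}\frac1N\log\sum_\sigma e^{\beta H_N(\sigma)},\qquad E_0=\lim_{N\to\infty}\frac1N\max_\sigma H_N(\sigma)$$
exist almost surely and in mean, and $0\le F(\beta)-\beta E_0\le\log2$.

Throughout, $c$ and $C$, with or without numerical subscripts, are positive constants depending only on $\xi$ and $h$. We write $A\asymp B$ for $cB\le A\le CB$. An event holds \emph{with overwhelming probability} if its complement has probability exponentially small in $N$, all other parameters being fixed.

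\begin{theorem}[Linear pseudogap]\label{gap}
There are a nonrandom probability measure $\nu$ on $[0,\infty)$ and a constant $\delta_0>0$ with the following properties.
\begin{itemize}
\item[$(i)$] Almost surely, $\mathcal L_N(\sigma^N)\to\nu$ weakly for every sequence $\sigma^N\in\Sigma_N$ with $H_N(\sigma^N)/N\to E_0$.
\item[$(ii)$] On $[0,\delta_0]$, the measure $\nu$ has a density that lies between $cx$ and $Cx$.
\item[$(iii)$] For each $0<\delta\le\delta_0$, with overwhelming probability every $\sigma$ with $H_N(\sigma)\ge N(E_0-c\delta^3)$ satisfies
$$c\delta^2\le\frac1N\#\{i:|h_i(\sigma)|\le\delta\}\le C\delta^2.$$
\end{itemize}
\end{theorem}

To describe positive temperature we recall the Parisi formula, in a convenient time variable. Fix $\beta>0$, set $b=\beta^2\xi'(1)$, and let $s:[0,b]\to[0,1]$ be the inverse of $\beta^2\xi'$. For a probability measure $\mu$ on $[0,b]$ with distribution function $\alpha(t)=\mu([0,t])$, let $\Phi$ solve
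$$\partial_t\Phi=-\tfrac12\bigl(\Phi''+\alpha(t)\Phi'^2\bigr),\qquad\Phi(b,y)=\log2\cosh y,$$
where primes denote derivatives in $y$. Then \cite{Tal,Pan14}
\begin{equation}\label{parisi}
F(\beta)=\min_\mu\Bigl(\Phi(0,\beta h)-\frac12\int_0^b\alpha(t)s(t)\,dt\Bigr).
\end{equation}
From now on $\mu$ is the minimizer, which is unique \cite{ACu}. Its image $\mu_\beta$ under $s$ is the Parisi measure, and $q_\beta=\max\supp\mu_\beta$ is the Edwards-Anderson parameter. The Parisi diffusion is
$$dX_t=\alpha(t)\Phi'(t,X_t)\,dt+dB_t,\qquad X_0=\beta h,$$
with $B$ a standard Brownian motion. Let $\nu_\beta$ be the law of $|X_b|/\beta$. The function $F$ is differentiable, and the entropy is $S(\beta)=F(\beta)-\beta F'(\beta)$.

\begin{theorem}[Low temperature laws]\label{lowT}
There is $\beta_0$ such that the following holds for all $\beta\ge\beta_0$, with $T=1/\beta$.
\begin{itemize}
\item[$(i)$] $S(\beta)\asymp T^2$, $\ F(\beta)-\beta E_0\asymp T^2$ and $E_0-F'(\beta)\asymp T^3$.
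\item[$(ii)$] $1-q_\beta\asymp T^2$, and $\mu_\beta([0,1-r])\asymp T/\sqrt r$ for $T^2\le r\le c$.
\item[$(iii)$] If $\sigma$ is sampled from the Gibbs measure proportional to $e^{\beta H_N}$, then $\mathcal L_N(\sigma)\to\nu_\beta$ weakly in probability. On $[0,c]$, the density of $\nu_\beta$ is $\asymp T+x$.
\end{itemize}
\end{theorem}

\begin{remark}[Sharpness]
The window $\delta^3$ in Theorem \ref{gap}$(iii)$ has the optimal order. By Theorem \ref{lowT}, a Gibbs sample at temperature $K\delta$ has energy per spin within $CK^3\delta^3$ of $E_0$. A fraction at least $cK\delta^2$ of its local fields lies in $[-\delta,\delta]$, which violates the upper bound when $K$ is large.
\end{remark}

The passage from the diffusion to the spin configurations rests on the next result. Let $\varphi:\R\to[0,1]$ be smooth with bounded derivatives, and put
$$\psi(\sigma)=\frac1N\sum_{i\le N}\varphi(h_i(\sigma)),\qquad\bar\varphi=\e\varphi(X_b/\beta),\qquad M=\xi''(1).$$

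\begin{theorem}[Local duality]\label{dual}
Let $G:[0,1]\to\R$ be smooth with $\|G'\|_\infty\|\varphi'\|_\infty\le\beta$. Assume that $G(v)\le\max_{j\le J}(\lambda_jv+d_j)$ on $[0,1]$ for some $\lambda_j\in[-1,1]$ and $d_j\in\R$, and that for all $N$ and $x\in\R^N$,
\begin{equation}\label{eta}
\Bigl|G'\Bigl(\frac1N\sum_i\varphi(x_i)\Bigr)\Bigr|\,\frac1N\sum_i|\varphi'(x_i)|\le\eta.
\end{equation}
Then for every $\varepsilon>0$, with overwhelming probability,
\begin{equation}\label{dual:eq}
\frac1N\log\sum_\sigma e^{\beta H_N(\sigma)+NG(\psi(\sigma))}\le F(\beta)+\max_{j\le J}\bigl((\lambda_j+\lambda_j^2)\bar\varphi+d_j\bigr)+4M\eta^2+\varepsilon.
\end{equation}
\end{theorem}

The essential feature of \eqref{dual:eq} is that the error $4M\eta^2$ contains no factor of $\beta$.

\subsection{Examples}

We give three applications of the results above.

\subsubsection{Gapped configurations in the SK model}

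For $\xi(s)=s^2/2$ we may take $H_N^0(\sigma)=(2N)^{-1/2}\sum_{i,j}g_{ij}\sigma_i\sigma_j$ with independent standard Gaussians $g_{ij}$. Then
$$h_i(\sigma)=h+(2N)^{-1/2}\sum_{j\ne i}(g_{ij}+g_{ji})\sigma_j.$$
At $h=0$ this model is known to have local maxima at which essentially all local fields are bounded away from zero \cite{DGZ,MSS}. Theorem \ref{gap}$(iii)$ shows that they are never near ground states. With overwhelming probability, a configuration with $|h_i(\sigma)|>\delta$ at all but $o(N)$ sites has energy below $N(E_0-c\delta^3)$. The same holds for every $\xi$ and $h$.

\subsubsection{The number of near ground states}

\begin{corollary}
Let $\mathcal N_N(\varepsilon)=\#\{\sigma:H_N(\sigma)\ge N(E_0-\varepsilon)\}$. For $0<\varepsilon\le c$, almost surely for all large $N$,
$$c\,\varepsilon^{2/3}\le N^{-1}\log\mathcal N_N(\varepsilon)\le C\varepsilon^{2/3}.$$
\end{corollary}

\begin{proof}
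By Markov's inequality, the upper limit is at most $F(\beta)-\beta E_0+\beta\varepsilon$. Take $\beta=\varepsilon^{-1/3}$ and use Theorem \ref{lowT}$(i)$. For the lower bound take $\beta=C_1\varepsilon^{-1/3}$, with $C_1$ so large that $E_0-F'(\beta)<\varepsilon$. Since $F$ is differentiable, $H_N/N$ concentrates at $F'(\beta)$ under the Gibbs measure. Hence $\mathcal N_N(\varepsilon)\ge\exp N(S(\beta)-o(1))$.
\end{proof}

\subsubsection{The squared Hamiltonian}

Let $h=0$. By \cite[Theorem 1]{AC}, for $m>0$,
$$V(m):=\lim_{N\to\infty}\frac1N\log\sum_\sigma\exp\frac{H_N(\sigma)^2}{2mN}=\sup_{\beta>0}\Bigl(F(\beta)-\frac{\beta^2m}2\Bigr).$$

\begin{corollary}
For $0<m\le c$, we have $V(m)-E_0^2/(2m)\asymp m^2$.
\end{corollary}

\begin{proof}
The difference is the supremum over $\beta$ of $F(\beta)-\beta E_0-\frac m2(\beta-E_0/m)^2$. By Theorem \ref{lowT}$(i)$, this is at least $cm^2$ at $\beta=E_0/m$ and at most $Cm^2$ for $\beta\ge E_0/(2m)$. For smaller $\beta$ it is at most $\log2-E_0^2/(8m)<0$.
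\end{proof}

\subsection{The Parisi diffusion near the origin}

In this subsection $\beta$ is larger than a constant depending on $\xi$ and $h$. We use the following standard properties \cite{ACp,ACu,JT}. The function $\Phi(t,\cdot)$ is smooth, even and strictly convex, and $\Phi'(t,\cdot)$ maps $\R$ onto $(-1,1)$. The process $m_t=\Phi'(t,X_t)$ is a martingale with $dm_t=\Phi''dB_t$ and $m_b=\tanh X_b$. The process $\Phi''(t,X_t)$ has drift $-\alpha\Phi''^2$. Define
$$g(t)=\e(1-m_t^2),\qquad\rho(t)=1-s(t),\qquad f(t)=\int_t^b(\rho(r)-g(r))\,dr.$$
The function $g$ is nonincreasing. The optimality conditions for $\mu$ \cite[Theorem 2 and Proposition 1]{Chen} state that for every $t\in\supp\mu$,
\begin{equation}\label{opt}
g(t)=\rho(t),\qquad\beta^2\xi''(s(t))\,\e\Phi''(t,X_t)^2\le1,\qquad f(t)=\min_{[0,b]}f.
\end{equation}
The derivative of the free energy is (see \cite{Pan08} and \cite[Chapter 3]{Book})
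\begin{equation}\label{der}
F'(\beta)=\beta\int_0^1\mu_\beta([0,q])\xi'(q)\,dq+hm_0.
\end{equation}
If $t\ge b/2$, then $s(t)\ge s_*:=(\xi')^{-1}(\xi'(1)/2)\in(0,1)$. Therefore $\xi''(s(t))\asymp1$ and $\rho(t)\asymp(b-t)/\beta^2$ for such $t$.

Let $u(r)=\e[1-m_r^2\,|\,X_t=y]$ for $r\ge t$. The drifts recalled above give $\Phi''(t,y)=u(b)-\int_t^b\alpha\,du$. Integrating by parts,
\begin{equation}\label{second}
\Phi''(t,y)=\alpha(t)a(t,y)^2+\int_{(t,b]}u(r)\,\mu(dr),\qquad a(t,y):=\sqrt{1-\Phi'(t,y)^2}.
\end{equation}
In particular $\Phi''\ge\alpha a^2$. Let $p(t,\cdot)$ be the density of $X_t$, and put $\kappa=2\beta h/b\le C/\beta$.

\begin{lemma}\label{shape}
Let $t\ge b/2$. Then $p(t,y)=e^{\alpha(t)\Phi(t,y)}w(t,y)$, where $w(t,\cdot)$ is log-concave and $w(t,y)\ge w(t,-y)$ for $y\ge0$. On each half-line, the functions
\begin{equation}\label{mono}
w(t,y)e^{-\kappa|y|}\qquad\text{and}\qquad p(t,y)a(t,y)e^{-\kappa|y|}
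\end{equation}
are nonincreasing in $|y|$. Moreover, $|\partial_y\log p(t,y)|\le2\alpha(t)+|y-\beta h|/t$.
\end{lemma}

\begin{proof}
By the formulas of Girsanov and It\^o, the law of $X$ on $[0,t]$ has density $\exp\int_0^t\alpha(r)\,d\Phi(r,W_r)$ with respect to a Brownian motion $W$ started at $\beta h$. Integration by parts gives the factorization, with
$$w(t,y)=\frac{e^{-(y-\beta h)^2/2t}}{\sqrt{2\pi t}}\ \e\exp\Bigl(-\int_{[0,t]}\Phi(r,W_r)\,\mu(dr)\Bigr).$$
Here $W_r=(1-r/t)\beta h+(r/t)y+W_r^\circ$, and $W^\circ$ is a Brownian bridge from $0$ to $0$. The integrand is jointly log-concave in $(y,W^\circ)$. Pr\'ekopa's theorem, applied to Riemann sums for the integral, shows that $w(t,\cdot)$ is log-concave. Differentiating,
\begin{equation}\label{logw}
\partial_y\log w(t,y)=\frac{\beta h-y}t-\int_{[0,t]}\frac rt\,\hat\e\,\Phi'(r,W_r)\,\mu(dr),
\end{equation}
where $\hat\e$ is the expectation under the reweighted bridge. This gives the last assertion.

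Reflecting a path after its first zero preserves its weight, because $\Phi$ is even. Every path from $\beta h\ge0$ to $-y\le0$ has a zero, so $w(t,-y)\le w(t,y)$. When $y=0$, the reflection preserves the reweighted bridge. The paths that vanish before time $r$ then contribute nothing to $\hat\e\Phi'(r,W_r)$, and the other paths contribute a nonnegative amount. Thus $0\le\partial_y\log w(t,0)\le\beta h/t\le\kappa$. By log-concavity, the first function in \eqref{mono} is monotone as claimed. So is the second, since for $y\ge0$,
$$\partial_y\log(e^{\alpha\Phi}a)=\Phi'\,(\alpha-\Phi''/a^2)\le0,$$
and $e^{\alpha\Phi}a$ is even.
\end{proof}

The next lemma says that over a final time interval of length $\tau$, the drift moves $X$ no further than the Brownian motion does.

\begin{lemma}\label{drift}
For $0<\tau\le b$, we have $\alpha(b-\tau)\le C/\sqrt\tau$.
\end{lemma}

\begin{proof}
Let $t=b-\tau$. Since $F'(\beta)\le E_0$ and $m_0\ge0$, formula \eqref{der} gives $\beta\alpha(b/2)(\xi(1)-\xi(s_*))\le E_0$. This settles the case $t\le b/2$, because $\sqrt\tau\le C\beta$. Replacing $t$ by the largest point of $\supp\mu\cap[0,t]$ does not change $\alpha(t)$ and does not decrease $\tau$. We may therefore assume that $t\in\supp\mu$ and $t>b/2$. We may also assume that $\alpha:=\alpha(t)>2\kappa$.

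On the half-line $y\ge0$, use $z=\Phi'(t,y)\in[0,1)$ as the variable, so that $a^2=1-z^2$. The inequality $\Phi''\ge\alpha a^2$ gives $\alpha y\le\operatorname{artanh}z$, whence $e^{\kappa y}\le C(1-z)^{-1/4}$. By Lemma \ref{shape}, $P(z):=pae^{-\kappa y}$ is nonincreasing. Consequently,
\begin{align*}
\int_0^\infty a^2p\,dy&\le\frac1\alpha\int_0^1p\,dz\le\frac C\alpha\int_0^1\frac{P(z)}{(1-z)^{3/4}}\,dz\le\frac C\alpha\int_0^{1/2}P(z)\,dz,\\
\int_0^\infty\Phi''^2p\,dy&\ge\alpha\int_0^1a^2p\,dz\ge\alpha\int_0^1aP(z)\,dz\ge c\alpha\int_0^{1/2}P(z)\,dz.
\end{align*}
The same inequalities hold on the other half-line. Hence $\alpha^2g(t)\le C\,\e\Phi''(t,X_t)^2$. By \eqref{opt}, the right side is at most $C/\beta^2$, while $g(t)=\rho(t)\ge c\tau/\beta^2$.
\end{proof}

Set $\tau_0=b-\max\supp\mu$. As $\alpha(b-\tau_0)=1$, Lemma \ref{drift} gives $\tau_0\le C$. It also gives
\begin{equation}\label{disp}
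|X_b-X_{b-\tau}-(B_b-B_{b-\tau})|\le C_0\sqrt\tau,\qquad0\le\tau\le b.
\end{equation}
Write $\ell(\tau)=\sqrt{1+\tau}$ and $\pi(\tau)=p(b-\tau,0)$. Since $\alpha\le1$, we have $\alpha(b-\tau)\le C/\ell(\tau)$. Fix $\tau_*=c_0\beta^2$, with $c_0$ so small that $\tau_*\le b/2$ and $\kappa\ell(\tau_*)\le1/4$ for all large $\beta$.

We shall use the Gaussian lower bound for diffusions with bounded drift \cite{Aronson}, in the following rescaled form. If the drift is bounded by $K/\sqrt\Delta$ on a time interval of length $\Delta$, then the transition density from $x$ to $y$ over this interval is at least $c(K)/\sqrt\Delta$ whenever $|x-y|\le K\sqrt\Delta$. On the interval $[0,b-\tau_*]$, this bound and Lemma \ref{drift} yield
\begin{equation}\label{macro}
\pi(\tau_*)\ge c/\beta.
\end{equation}

\begin{lemma}\label{harnack}
Let $0\le\tau\le\tau_*$, $t=b-\tau$ and $\ell=\ell(\tau)$.
\begin{itemize}
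\item[$(i)$] $p(t,y)\asymp\pi(\tau)$ for $|y|\le\ell$, and $p(t,y)\le\pi(\tau)e^{C|y|/\ell}$ for all $y$.
\item[$(ii)$] $g(t)\asymp\ell\,\pi(\tau)$.
\item[$(iii)$] If $K\ge1$, $0\le\tau'<\tau$ and $\alpha\le K/\sqrt\tau$ on $[b-\tau,b-\tau')$, then $\pi(\tau')\ge c'(K)\pi(\tau)$, where $c'(K)>0$ depends only on $K$, $\xi$ and $h$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{shape}, $|\partial_y\log p(t,y)|\le C/\ell$ for $|y|\le\ell$, and $p(t,y)\le\pi(\tau)e^{(\alpha(t)+\kappa)|y|}$ for all $y$. This proves $(i)$.

For $(ii)$, recall that $\Phi'(t,y)=\e[\tanh X_b\,|\,X_t=y]$. Suppose that $0\le y\le\ell$. With probability at least $c$ we have $B_b-B_t\le-(C_0+1)\sqrt\tau$, and then $X_b\le1$ by \eqref{disp}. Hence $a(t,y)\ge c$ for $|y|\le\ell$, and $(i)$ gives $g(t)\ge c\ell\pi(\tau)$. In the other direction, $1-\tanh x\le2e^{-x/\ell}$ for all real $x$. Together with \eqref{disp}, this implies $a(t,y)\le Ce^{-|y|/(2\ell)}$. By \eqref{mono}, $pa\le\pi(\tau)e^{\kappa|y|}$. Therefore
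$$g(t)=\int a^2p\,dy\le C\pi(\tau)\int e^{-|y|/(2\ell)+\kappa|y|}\,dy\le C\ell\pi(\tau).$$

For $(iii)$, let $\Delta=\tau-\tau'$. Integrate the lower bound on the transition density over starting points $|x|\le\sqrt\Delta$, and use $(i)$.
\end{proof}

We come to the main estimate. Its proof rests on a simple observation: across a gap in the support of $\mu$, the drift is too weak to deplete the origin.

\begin{lemma}\label{origin}
For $0\le\tau\le\tau_*$, we have $\pi(\tau)\asymp\ell(\tau)/\beta^2$. Moreover, $\tau_0\asymp1$, and $\alpha(b-\tau)\asymp1/\ell(\tau)$ for $0\le\tau\le c\beta^2$.
\end{lemma}

\begin{proof}
Call $\tau\in[0,\tau_*]$ a \emph{contact} if $b-\tau\in\supp\mu$. At a contact, \eqref{opt} and Lemma \ref{harnack}$(ii)$ give
\begin{equation}\label{contact}
\pi(\tau)\asymp\frac{\tau}{\ell(\tau)\beta^2}.
\end{equation}

For the lower bound, first let $\tau\ge1$. Let $\tau_2$ be the smallest number in $[\tau,\tau_*]$ that is a contact or equals $\tau_*$. By \eqref{contact} or \eqref{macro}, $\pi(\tau_2)\ge c\sqrt{\tau_2}/\beta^2$. On $[b-\tau_2,b-\tau)$, the function $\alpha$ is constant and equal to $\alpha(b-\tau_2)\le C/\sqrt{\tau_2}$. Lemma \ref{harnack}$(iii)$ gives $\pi(\tau)\ge c\pi(\tau_2)\ge c\sqrt\tau/\beta^2$. If $\tau<1$, the same lemma and $\alpha\le1$ give $\pi(\tau)\ge c\pi(1)$.

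For the upper bound, first let $\tau\le\tau_0$. Then $g(b-\tau)\le g(b-\tau_0)=\rho(b-\tau_0)\le C/\beta^2$, and Lemma \ref{harnack}$(ii)$ applies. If $\tau>\tau_0$, let $\tau_1$ be the largest contact in $[0,\tau]$. On $[b-\tau,b-\tau_1)$, the function $\alpha$ equals $\alpha(b-\tau)\le C/\sqrt\tau$. Hence $\pi(\tau)\le C\pi(\tau_1)\le C\sqrt\tau/\beta^2$.

Comparing the lower bound on $\pi(\tau_0)$ with \eqref{contact} shows that $\tau_0\ge c$. Finally, suppose that $1\le\tau\le\tau_*/K$ and $\alpha(b-\tau)\le1/\sqrt{K\tau}$. Then Lemma \ref{harnack}$(iii)$ gives $\pi(\tau)\ge c'(1)\pi(K\tau)$. This contradicts $\pi\asymp\ell/\beta^2$ if $K$ is a large enough constant. So $\alpha(b-\tau)\ge c/\sqrt\tau$ for $1\le\tau\le c\beta^2$. The range $\tau<1$ follows by monotonicity.
\end{proof}

\begin{lemma}\label{terminal}
We have $\p(|X_b|\le L)\le CL^2/\beta^2$ for all $L\ge1$, and $\p(|X_b|\le L)\ge cL^2/\beta^2$ for $1\le L\le c_1\beta$. The density of $|X_b|$ is $\asymp(1+y)/\beta^2$ for $0\le y\le c_2\beta$.
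\end{lemma}

\begin{proof}
The upper bound is trivial if $L^2>\tau_*$. Otherwise take $\tau=L^2$. By \eqref{disp},
$$\p(|X_b|\le L\,|\,X_{b-\tau}=y)\le Ce^{-y^2/(4\tau)}.$$
Integrating with Lemmas \ref{harnack}$(i)$ and \ref{origin} gives the bound $CL\pi(\tau)\le CL^2/\beta^2$.

For the lower bound, let $L\ge C_0+3$ and $\tau=L^2/(C_0+3)^2$. If $|X_{b-\tau}|\le\sqrt\tau$ and $|B_b-B_{b-\tau}|\le\sqrt\tau$, then $|X_b|\le L$. This event has probability at least $c\sqrt\tau\pi(\tau)\ge cL^2/\beta^2$. For smaller $L$, use $p(b,y)\asymp\beta^{-2}$ on $[-1,1]$.

By Lemma \ref{shape}, the density of $|X_b|$ is $\asymp v(y)/\beta^2$, where $v(y)=\beta^2e^yw(b,y)$ is log-concave. We have shown that $v\asymp1$ on $[0,1]$ and $\int_0^Lv\asymp L^2$ for $1\le L\le c_1\beta$. Choose a constant $K>1$ such that $\int_L^{KL}v\ge L^2$ for $1\le L\le c_1\beta/K$. If $K\le y\le c_1\beta/K$, then each of $[y/K,y]$ and $[y,Ky]$ contains a point where $v\ge y/K^2$. By log-concavity, $v(y)\ge y/K^2$. Log-concavity also gives $v\ge c$ on $[1,K]$. Thus $v(y)\ge c_3(1+y)$ on $[0,c_1\beta/K]$.

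Now let $y\ge1$ lie in this interval, and suppose that $v(y)\ge c_3y/2$. Interpolating between $y/2$ and $y$, we get $v\ge(c_3yv(y)/2)^{1/2}$ on $[3y/4,y]$. As $\int_0^yv\le Cy^2$, it follows that $v(y)\le Cy$.
\end{proof}

\subsection{Proofs of Theorems \ref{gap}, \ref{lowT} and \ref{dual}}

We begin with the duality bound. It is proved by Guerra's interpolation \cite{Guerra}, applied to the Hamiltonian and the local fields at the same time. The new terms are absorbed by completing a square in Guerra's remainder.

For odd interactions we need Talagrand's positivity principle \cite[Theorem 3.4]{Book}. It provides an independent random perturbation of the Hamiltonian, conditionally Gaussian with variance $o(N)$, with the following property. Tilt any probability measure on $\Sigma_N$ by the perturbation and draw two samples. For each $\varepsilon>0$, the expected probability that their overlap is below $-\varepsilon$ tends to zero, uniformly in the measure.

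\begin{proof}[\bf Proof of Theorem \ref{dual}]
Taylor's formula gives, uniformly in $\sigma,\sigma'$ and with $R=R(\sigma,\sigma')$ and $h_i^0=h_i-h$,
\begin{equation}\label{cov}
\begin{split}
\e H_N^0(\sigma)h_i^0(\sigma')&=\sigma_i\xi'(R)+O(N^{-1}),\\
\e h_i^0(\sigma)h_j^0(\sigma')&=\delta_{ij}\bigl(\xi'(R)+O(N^{-1})\bigr)+N^{-1}\xi''(R)\sigma_i'\sigma_j+O(N^{-2}).
\end{split}
\end{equation}
Hence $\beta H_N^0(\sigma)+\sum_ia_ih_i^0(\sigma)$ has variance $O(N)$ whenever the $a_i$ are bounded. The left side of \eqref{dual:eq} is therefore an $O(N^{-1/2})$-Lipschitz function of the underlying standard Gaussians. By Gaussian concentration, it suffices to bound the upper limit of its expectation.

Let $\mu'$ be a finitely supported probability measure on $[0,1]$ with atoms at $0$ and $1$. Let $(v_\gamma)$ be the Ruelle probability cascade whose overlap $q_{\gamma,\gamma'}$ has law $\mu'$, with $q_{\gamma,\gamma}=1$; see \cite[Section 2.3]{Book}. Take independent centered Gaussian processes $z_1,\dots,z_N$ with covariance $\xi'(q_{\gamma,\gamma'})$ and $y$ with covariance $\theta(q_{\gamma,\gamma'})$, where $\theta(q)=q\xi'(q)-\xi(q)$. For $\omega=(\sigma,\gamma)$ and $0\le u\le1$, set
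\begin{align*}
U(\omega)&=\beta\sqrt u\,\bigl(H_N^0(\sigma)+\sqrt N\,y(\gamma)\bigr)+\beta\sqrt{1-u}\sum_i\sigma_iz_i(\gamma)+\beta h\sum_i\sigma_i,\\
Y_i(\omega)&=h+\sqrt u\,h_i^0(\sigma)+\sqrt{1-u}\,z_i(\gamma),\\
\Lambda(u)&=\frac1N\e\log\sum_\omega v_\gamma\exp\Bigl(U(\omega)+NG\Bigl(\frac1N\sum_i\varphi(Y_i(\omega))\Bigr)\Bigr).
\end{align*}
We add the perturbation from the positivity principle to the exponent. This changes $\Lambda(0)$ and $\Lambda(1)$ by $o(1)$. Denote the resulting Gibbs average by $\la\cdot\ra$.

Let $a_i=G'(N^{-1}\sum_j\varphi(Y_j))\varphi'(Y_i)$ be the derivative of the exponent with respect to $Y_i$. By assumption, $|a_i|\le\beta$ and $N^{-1}\sum_i|a_i|\le\eta$. Gaussian integration by parts and \eqref{cov} give
\begin{equation}\label{ibp}
\Lambda'(u)=\tfrac12\e\la D(\omega,\omega)-D(\omega,\omega')\ra+O(N^{-1}).
\end{equation}
Here, with $q=q_{\gamma,\gamma'}$, $d=\xi'(R)-\xi'(q)$ and $a_i'=a_i(\omega')$,
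\begin{align*}
D(\omega,\omega')={}&\beta^2\bigl(\xi(R)-\xi(q)-\xi'(q)(R-q)\bigr)+\frac dN\sum_i(\beta\sigma_ia_i'+\beta\sigma_i'a_i+a_ia_i')\\
&+\xi''(R)\Bigl(\frac1N\sum_ia_i\sigma_i'\Bigr)\Bigl(\frac1N\sum_ja_j'\sigma_j\Bigr).
\end{align*}
The second derivatives of the exponent belong to the error in \eqref{ibp}. Indeed, they are $O(\delta_{ij}+N^{-1})$, and at a single $\omega$ the covariances of $(Y_i)$ at $u=0$ and $u=1$ differ entrywise by $O(N^{-1})$.

If $\omega'=\omega$, then $R=q=1$ and $D\le M\eta^2$. On $[0,1]$, the function $\xi'$ is nondecreasing and $M$-Lipschitz. So for $R\ge0$ the first term of $D$ is at least $\beta^2d^2/(2M)$, and
$$D(\omega,\omega')\ge\frac{\beta^2d^2}{2M}-3\beta\eta|d|-M\eta^2\ge-\frac{11}2M\eta^2.$$
The function $D$ is bounded, and the last lower bound holds up to $O(\varepsilon)$ for $R\ge-\varepsilon$. Apply the positivity principle to the marginal of $\sigma$, conditionally on all other randomness. We obtain $\Lambda(1)\le\Lambda(0)+4M\eta^2+o(1)$.

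Up to $o(1)$, the quantity $\Lambda(1)$ is the expectation of the left side of \eqref{dual:eq} plus $\frac{\beta^2}2\int_0^1\mu'([0,q])q\xi''(q)\,dq$. At $u=0$, the fields $Y_i=h+z_i(\gamma)$ do not depend on $\sigma$. Summing over $\sigma$ and using the affine majorants of $G$, we get
$$\Lambda(0)\le\frac1N\e\log\sum_\gamma v_\gamma\sum_{j\le J}A_j(\gamma)+o(1),\qquad A_j=e^{Nd_j}\prod_i2\cosh(\beta Y_i)e^{\lambda_j\varphi(Y_i)}.$$
Averages over the cascade are computed recursively \cite[Theorem 2.9]{Book}, by taking expectations and powers with exponents in $(0,1]$. Both operations are subadditive. Hence, as in \cite{Potts},
$$\e\log\sum_\gamma v_\gamma\sum_jA_j(\gamma)\le\frac{\log J}{\mu'(\{0\})}+\max_j\e\log\sum_\gamma v_\gamma A_j(\gamma).$$
The recursion also factorizes over $i$, so
$$\frac1N\e\log\sum_\gamma v_\gamma A_j(\gamma)=d_j+\Phi(0,\beta h)+\e\log\la e^{\lambda_j\varphi(Y_1)}\ra_0.$$
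In this display $\Phi$ corresponds to $\mu'$, and $\la\cdot\ra_0$ is the average with weights proportional to $v_\gamma\cosh\beta Y_1(\gamma)$. Since $0\le\varphi\le1$ and $|\lambda_j|\le1$, the last term is at most $(\lambda_j+\lambda_j^2)\e\la\varphi(Y_1)\ra_0$. Differentiating the recursion with respect to its terminal condition shows that $\e\la\varphi(Y_1)\ra_0=\e\varphi(X_b/\beta)$, for the diffusion corresponding to $\mu'$.

Finally, let $\mu'\to\mu_\beta$ weakly. Then $\Phi$ and $\Phi'$ converge uniformly \cite{ACp}, so the diffusions converge by Gronwall's lemma. The Parisi formula \eqref{parisi} now gives \eqref{dual:eq}.
\end{proof}

We record the linear case. Suppose that $\beta\ge1$, $\|\varphi'\|_\infty\le1$ and $|\lambda|\le1$. With $G(v)=\lambda v$ and $\eta=|\lambda|$, Theorem \ref{dual} gives, with overwhelming probability,
\begin{equation}\label{linear}
\frac1N\log\sum_\sigma e^{\beta H_N(\sigma)+N\lambda(\psi(\sigma)-\bar\varphi)}\le F(\beta)+C\lambda^2+\varepsilon.
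\end{equation}
Fix a countable family $\mathcal F$ of smooth even functions $\varphi:\R\to[0,1]$, with bounded derivatives and $\|\varphi'\|_\infty\le1$, that determines weak convergence of probability measures on $[0,\infty)$.

\begin{proof}[\bf Proof of Theorem \ref{lowT}]
Part $(ii)$ is Lemma \ref{origin} in the variable $s$. The density bound in $(iii)$ is Lemma \ref{terminal} after rescaling. For the convergence in $(iii)$, apply \eqref{linear} with $\varphi\in\mathcal F$ and $\lambda$ a small positive or negative multiple of $\delta$. By Markov's inequality, the set $\{|\psi-\bar\varphi|\ge\delta\}$ has exponentially small Gibbs probability.

We turn to $(i)$. Let $I(y)=\log2\cosh y-y\tanh y$. It\^o's formula gives
\begin{align*}
\Phi(0,\beta h)&=\e\log2\cosh X_b-\frac12\int_0^b\alpha(1-g)\,dt,\\
\e X_bm_b&=\beta hm_0+\int_0^b\bigl(\alpha(1-g)+\e\Phi''(t,X_t)\bigr)\,dt.
\end{align*}
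Substituting in \eqref{parisi},
$$F(\beta)=\e I(X_b)+\beta hm_0+\int_0^b\e\Phi''(t,X_t)\,dt+\frac12\int_0^b\alpha(\rho-g)\,dt.$$
Take the expectation in \eqref{second} and use $g=\rho$ on $\supp\mu$. This yields
$$\e\Phi''(t,X_t)=\alpha(t)g(t)+\int_{(t,b]}\rho\,d\mu=\alpha(t)\bigl(g(t)-\rho(t)\bigr)+\int_t^b\alpha(r)\,ds(r).$$
By \eqref{der}, the integral over $t$ of the last term is $\int_0^b\alpha(r)r\,ds(r)=\beta F'(\beta)-\beta hm_0$. Also $\int_0^b\alpha(\rho-g)\,dt=\int f\,d\mu=\min f$ by \eqref{opt}. We conclude that
$$S(\beta)=\e I(X_b)-\tfrac12\min f.$$
Since $c\,1_{\{|y|\le1\}}\le I(y)\le Ce^{-|y|}$, Lemma \ref{terminal} gives $\e I(X_b)\asymp\beta^{-2}$. Since $f(b)=0$ and $\min f=f(b-\tau_0)$,
$$0\le-\min f\le\tau_0\,g(b-\tau_0)\le C\beta^{-2}.$$
Thus $S(\beta)\asymp\beta^{-2}$.

The identity $(F/\beta)'=-S/\beta^2$ now gives $F(\beta)/\beta-E_0\asymp\beta^{-3}$. Next, $E_0-F'(\beta)\le S(\beta)/\beta\le C\beta^{-3}$. For the reverse inequality, choose a constant $K$ such that $S(K\beta)\le S(\beta)/2$. By convexity of $F$,
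$$\tfrac12S(\beta)\le S(\beta)-S(K\beta)=\int_\beta^{K\beta}x\,dF'(x)\le K\beta\,(E_0-F'(\beta)).$$
This completes the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{gap}]
Let $\varphi\in\mathcal F$ and $\beta\ge\beta_0$. In \eqref{linear}, take $\lambda=\pm1/\beta$ and keep a single term of the sum. Theorem \ref{lowT}$(i)$ and the Borel-Cantelli lemma show that almost surely, for every sequence with $H_N(\sigma^N)/N\to E_0$,
\begin{equation}\label{near}
\limsup_{N\to\infty}\Bigl|\psi(\sigma^N)-\int\varphi\,d\nu_\beta\Bigr|\le\beta\bigl(F(\beta)-\beta E_0+C\beta^{-2}\bigr)\le\frac C\beta.
\end{equation}
Applying this to the ground state at two temperatures, we see that $\int\varphi\,d\nu_\beta$ is Cauchy as $\beta\to\infty$. The measures $\nu_\beta$ are tight by \eqref{disp} with $\tau=b$, so they converge to some $\nu$. Letting $\beta\to\infty$ along the integers in \eqref{near} proves $(i)$. The density bounds in Theorem \ref{lowT}$(iii)$ pass to the weak limit, which proves $(ii)$.

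For $(iii)$ we use a nonlinear $G$. Let $L\ge1$ be a constant to be chosen, let $\delta$ be small, and take $\beta=L/\delta$ and $\varphi(x)=\sech(x/\delta)$. Write $\psi_\delta$ for the corresponding $\psi$. Then $|\varphi'|\le\varphi/\delta$. Lemma \ref{terminal} gives $\bar\varphi\asymp\delta^2$, with constants independent of $L$.

Choose a smooth function $G_0$ with $0\le G_0'\le1$, equal to $v$ on $[0,2\bar\varphi]$ and constant on $[3\bar\varphi,\infty)$. For $0<\lambda\le1$, both $G=\lambda G_0$ and $G=-\lambda G_0$ satisfy $\|G'\|_\infty\|\varphi'\|_\infty\le1/\delta\le\beta$. They satisfy \eqref{eta} with $\eta=3\lambda\bar\varphi/\delta$, and $\eta^2\le C\lambda^2\bar\varphi$. Moreover,
$$\lambda G_0(v)\le\lambda v,\qquad-\lambda G_0(v)\le\max(-\lambda v,-2\lambda\bar\varphi).$$
By Theorem \ref{dual}, with overwhelming probability every $\sigma$ satisfies, for both signs,
$$\frac{\beta H_N(\sigma)}N\pm\lambda G_0(\psi_\delta(\sigma))\le F(\beta)\pm\lambda\bar\varphi+C\lambda^2\bar\varphi.$$
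Fix $\lambda$ to be a small constant, independent of $L$. If $\psi_\delta(\sigma)\ge2\bar\varphi$, use the plus sign, and if $\psi_\delta(\sigma)\le\bar\varphi/2$, use the minus sign. In either case $\beta H_N(\sigma)/N\le F(\beta)-c_4\delta^2$, and Theorem \ref{lowT}$(i)$ gives
$$\frac{H_N(\sigma)}N\le E_0+\frac C{\beta^3}-\frac{c_4\delta^2}\beta=E_0-\Bigl(\frac{c_4}L-\frac C{L^3}\Bigr)\delta^3.$$
Now fix $L$ so large that the bracket is positive. We have shown that for each small $\delta$, with overwhelming probability,
\begin{equation}\label{soft}
H_N(\sigma)\ge N(E_0-c\delta^3)\quad\Longrightarrow\quad c_5\delta^2\le\psi_\delta(\sigma)\le C_5\delta^2.
\end{equation}

The upper bound in $(iii)$ follows at once, since $1_{\{|x|\le1\}}\le2\sech x$. For the lower bound, use $\sech x\le1_{\{|x|\le K\}}+2e^{-K/2}\sech(x/2)$, and apply \eqref{soft} at the scales $\delta/K$ and $2\delta/K$. If $H_N(\sigma)\ge N(E_0-c\delta^3/K^3)$, then
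$$\frac1N\#\{i:|h_i(\sigma)|\le\delta\}\ge\psi_{\delta/K}(\sigma)-2e^{-K/2}\psi_{2\delta/K}(\sigma)\ge\bigl(c_5-8C_5e^{-K/2}\bigr)\frac{\delta^2}{K^2}.$$
Taking $K$ to be a large constant finishes the proof.
\end{proof}

\end{document}
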